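# Constrained Ramsey numbers of trees: a proof of the Jamison–Jiang–Ling conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The constrained Ramsey number $f(S,T)$ is the least $n$ such that every edge-colouring of $K_n$, with any number of colours, contains a monochromatic copy of $S$ or a rainbow copy of $T$. In 2003, Jamison, Jiang and Ling conjectured that $f(S,T)=O(st)$ for all trees $S$ and $T$ of sizes $s$ and $t$. We prove this conjecture. The best previous bounds were $O(st\cdot\operatorname{diam}T)$ in general, and $st$ times a function of inverse Ackermann type when $T$ is a path.

## 1. Introduction

A subgraph of an edge-coloured graph is *rainbow* if its edges have distinct colours. The canonical Ramsey theorem of Erdős and Rado [1] implies that $f(S,T)$ is finite whenever $T$ is a forest.

Let $S$ be a tree with $s$ edges and $T$ a tree with $t$ vertices. Jamison, Jiang and Ling [5] proved that
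$$\Omega(st)\le f(S,T)\le O(st\cdot \operatorname{diam}T)\le O(st^2),$$
and conjectured that $f(S,T)=O(st)$. Later work concentrated on the path $T=P_t$, where their bounds are furthest apart.

- Wagner [9] proved $f(S,P_t)=O(s^2t)$.
- Loh and Sudakov [8] proved $f(S,P_t)=O(st\log t)$, and asked for a better bound for general trees.
- Gishboliner, Milojević, Sudakov and Wigderson [3] proved $f(S,P_t)=O_k(st\,\alpha_k(t))$ for every $k$, where $\alpha_k$ is the $k$th function of the inverse Ackermann hierarchy.

To our knowledge, the conjecture was open even for paths, and the bound of [5] was the best known for general trees. When $T$ is only required to be properly coloured, Pikhurko and Sudakov [8, Appendix] obtained $O(st+t^2)$.

We prove the conjecture in full. We have not tried to optimise the constants.

**Theorem 1.** *Let $S$ be a tree with $s\ge1$ edges and $T$ a tree with $t\ge3$ vertices. Then*
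$$\lfloor s/2\rfloor(t-2)<f(S,T)\le 32000\,st .$$
*If $T$ is a path, then $f(S,T)\le 1000\,st$.*

The upper bounds are new. The lower bound is the following standard construction. Take classes $V_i$, for $i\in\mathbb Z_m$, each of size $\lfloor s/2\rfloor$. Give colour $i+j$ to the edges between $V_i$ and $V_j$, where $i=j$ is allowed. Every monochromatic component has at most $s$ vertices, so there is no monochromatic $S$. For $m=t-2$ there are too few colours for a rainbow $T$.

Call an edge-colouring of $K_n$ *$s$-sparse* if the edges can be oriented so that every vertex has at most $s$ out-edges of each colour.

**Theorem 2.** *Let $s,t$ be positive integers and $n\ge 32000\,st$. Every $s$-sparse colouring of $K_n$ contains a rainbow copy of every forest with at most $t$ vertices.*

A graph of minimum degree at least $s$ contains every tree with $s$ edges. So if there is no monochromatic $S$, then every colour class is $(s-1)$-degenerate, and the colouring is $s$-sparse. Thus Theorem 2 gives the general upper bound in Theorem 1. The bound for paths follows in the same way from Proposition 9.

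The theorem also applies to the *Erdős–Rado number* $ER(T)$, the least $n$ that forces a monochromatic, rainbow or lexicographic copy of $T$. A copy is *lexicographic* if, for some ordering of its vertices, two edges have the same colour exactly when they have the same first vertex. The previous bound for paths was $ER(P_t)=O_k(t^2\alpha_k(t))$ [3].

**Corollary 3.** *Every tree $T$ on $t$ vertices has $ER(T)=O(t^2)$. For trees of bounded maximum degree, and in particular for paths, $ER(T)=\Theta(t^2)$.*

*Proof.* We have $ER(T)\le f(T,T)$. As observed in [3], a lexicographic copy of $T$ uses at least $(t-1)/\Delta(T)$ colours. The construction above, with $s=t-1$ and $m=\lceil (t-1)/\Delta(T)\rceil-1$, therefore gives the lower bound. ∎

### Method and credit

The key idea comes from the work of Girão, Illingworth, Michel, Savery and Scott [2] on flashes and rainbows in tournaments. They separate vertices according to whether a long rainbow ends there. A vertex where one does end has few outgoing colours, since otherwise the rainbow could be extended. To make extensions possible they use *robust* vertices, at which long rainbows avoiding any prescribed colour end. This notion goes back to Lefmann, Rödl and Thomas [7]. In [2], robust vertices are found using an ordering that maximises the number of forward edges.

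We apply this idea in the framework of Wagner [9] and Loh and Sudakov [8]. There, vertices are labelled by colours, and an edge whose colour is the label of one of its ends becomes an arc. The remaining "rogue" edges serve to join directed paths. The same orderings, called median orders, are central in [8], and our greedy embedding along such an ordering follows Havet and Thomassé [4].

For paths, we sort the vertices by how robust they are. The vertices of robustness about $\ell$ span few rogue colours, and each such colour accounts for more than $\ell$ vertices of the path we are building. This lets us add up the contributions of all scales $\ell$ while losing only a constant factor.

For trees, the number of available rogue edges determines a height $d$. The part of $T$ below height $d$ is grown from robust vertices. The rogue edges reduce the remaining part to a union of paths and a small forest, which is handled by induction. This step refines the standard dichotomy between leaves and bare paths (see, for example, [6]).

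## 2. Layers and labels

From now on, $c$ is an $s$-sparse colouring of $K_n$, with a fixed orientation witnessing this. The words *out-edge* and *out-neighbour* refer to this orientation. The restriction of $c$ to any vertex subset is again $s$-sparse. Counting edges by their tails shows that
$$\text{any $\rho$ colours appear on at most $s\rho|X|$ edges inside a vertex set $X$.}\tag{1}$$
For a graph $H$, we write $|H|$ for its number of vertices.

**Lemma 4 (layers).** *Let $t,z_1,\dots,z_q$ be positive integers with $n\ge2\sum z_i$. Then at least one of the following holds.*

*(a) For every set $\Phi$ of at most $t$ colours, every tree on at most $t$ vertices has a rainbow copy avoiding $\Phi$.*

*(b) There are disjoint vertex sets $L_1,\dots,L_q,W$ with $|L_i|=z_i$ and $|W|\ge n-2\sum z_i$, such that for each $i$, every vertex of $L_{i+1}\cup\dots\cup L_q\cup W$ has out-edges to all but at most $3st$ vertices of $L_i$.*

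*Proof.* Suppose some nonempty vertex set induces minimum out-degree at least $3st$. Embed the tree greedily in this set, along out-edges. At each step fewer than $t$ vertices have been used, and at most $2t$ colours have been used or lie in $\Phi$. This excludes fewer than $t+2st\le3st$ out-neighbours, so (a) holds.

Otherwise we can pick $z_1$ vertices one at a time, each having fewer than $3st$ out-neighbours among the vertices not yet picked. Let $L_1$ be the set picked. Fewer than $3stz_1$ edges are directed from $L_1$ to its complement. Hence at most $z_1$ vertices of the complement receive more than $3st$ of these edges. Discard those vertices, and repeat the procedure in what remains of the complement to find $L_2,\dots,L_q$. Let $W$ be the set left at the end. ∎

In case (b), we call the sets $L_i$ *layers*, and say that the vertices of $L_{i+1}\cup\dots\cup L_q\cup W$ are *below* $L_i$.

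**Lemma 5 (extension).** *Let $u$ be below a layer $L$, and let $Y\subseteq L$ with $|Y|\ge10st$. Given at most $t$ forbidden vertices and at most $5t$ forbidden colours, there is $y\in Y$ such that neither $y$ nor $c(uy)$ is forbidden.*

*Proof.* The vertex $u$ has at least $7st$ out-neighbours in $Y$, of which at most $t+5st$ are excluded. ∎

In both applications of Lemma 4, the last two layers will be $B$ and $A$, in this order, with
$$|B|=400st,\qquad |A|=60st .$$
Thus $A$ is below $B$, and $W$ is below both. We work in this setting until the end of Section 3.

Call $v\in B$ *heavy* if more than half of the edges between $v$ and $A$ have the same colour, and *light* otherwise. For heavy $v$, call this colour the *label* $\lambda(v)$, and put
$$A(v)=\{w\in A: c(vw)=\lambda(v)\}.$$
Then $|A(v)|>30st$.

**Lemma 6.** *Every colour is the label of at most $3s$ heavy vertices.*

*Proof.* Suppose $3s$ heavy vertices have the same label. Together with $A$, they form a set of at most $63st$ vertices spanning more than $90s^2t$ edges of one colour. This contradicts (1). ∎

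**Lemma 7 (connecting through light vertices).** *Suppose $B$ has at least $60st$ light vertices, and let $u,u'\in W$ be distinct. Given at most $t$ forbidden vertices and at most $2t$ forbidden colours, there is a rainbow path $u\,w\,v\,w'\,u'$, with $w,w'\in A$ and $v\in B$, that has no forbidden colour and no forbidden internal vertex.*

*Proof.* Choose $w,w'\in A$ and a light vertex $v$ independently and uniformly at random. Consider the four ordered pairs
$$(u,w),\quad (u',w'),\quad (w,v),\quad (w',v).$$
Call a pair *good* if it is an out-edge of its first vertex and its colour is not forbidden. Given the first vertex, the second is uniform in a set of at least $60st$ vertices of a higher layer. So each pair fails to be good with probability at most $(3st+2st)/(60st)=5/60$. The probability that one of $w,w',v$ is forbidden is at most $3/60$.

Given $w$, the probability that $(u',w')$ is good and has colour $c(uw)$ is at most $s/(60st)\le1/60$. Given $w$ and $w'$, the probability that one of $(w,v),(w',v)$ is good and has colour $c(uw)$ or $c(u'w')$ is at most $4/60$. Finally, since $v$ is light, $c(wv)=c(w'v)$ has probability at most $1/2$. This last event includes the event $w=w'$.

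These bounds sum to $(20+3+1+4+30)/60<1$, so some choice gives the required path. ∎

## 3. Robust vertices

Let $x,y$ be heavy vertices with different labels. We say there is an *arc* from $x$ to $y$ if $c(xy)=\lambda(y)$. We call the edge $xy$ *rogue* if $c(xy)\notin\{\lambda(x),\lambda(y)\}$. Thus $xy$ is either rogue or an arc in exactly one direction. An edge whose ends have the same label is neither rogue nor an arc. Arcs are unrelated to the orientation fixed in Section 2.

An *out-copy* of a rooted tree $R$ is a copy of $R$ on heavy vertices with pairwise distinct labels, in which every edge is an arc from parent to child. An *in-copy* is defined in the same way, with arcs from child to parent. An out-copy is rainbow, since its edge colours are the labels of its non-root vertices. The *height* of $R$ is the largest distance from the root to a vertex.

**Lemma 8.** *Let $X$ be a set of heavy vertices, and suppose the rogue edges inside $X$ use at most $\rho$ colours. Let $d,m$ be positive integers. Then at least*
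$$|X|/2-4s\rho d-6sm$$
*vertices $v\in X$ have the following property.*

> *For every rooted tree $R$ of height at most $d$, and every set $\Psi$ of colours with $\lambda(v)\notin\Psi$ and $|R|+|\Psi|\le m$, there is an out-copy of $R$ in $X$, rooted at $v$, with no label in $\Psi$.*

*The same statement holds with in-copies in place of out-copies.*

*Proof.* Put $\Delta=4s\rho$. By (1), there are $N\ge|X|/2$ vertices of $X$ that each lie in at most $\Delta$ rogue edges inside $X$. Order them as $x_1,\dots,x_N$ so as to maximise the number of forward arcs. We identify these vertices with their indices, and all intervals below are intervals of integers.

For every interval $I=(q,q']$, there are at least as many arcs from $x_q$ to $I$ as from $I$ to $x_q$. Otherwise, moving $x_q$ to just after $x_{q'}$ would increase the number of forward arcs.

We show that $v=x_p$ has the required property whenever $p\le N-\Delta d-6sm$. Map the root of $R$ to $x_p$, and embed the other vertices one at a time, parents before children. At any moment, let $U$ be the set of indices whose label lies in $\Psi$ or is the label of a vertex already used. The set $U$ only grows. By Lemma 6, $|U|\le3s(m-1)$ as long as the embedding is incomplete.

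Suppose $x_q$ has been used, and every arc from $x_q$ to an interval $I=(q,q']$ ends in $U$. Then
$$|I|\le\Delta+2|I\cap U|.\tag{2}$$
Indeed, the vertices of $I$ that receive an arc from $x_q$ or share its label all lie in $U$. By the choice of ordering, at most $|I\cap U|$ vertices of $I$ send an arc to $x_q$. The remaining vertices of $I$ are joined to $x_q$ by rogue edges, so there are at most $\Delta$ of them.

We maintain the following invariant: if a vertex at distance $j$ from the root of $R$ is mapped to $x_q$, then $q\ge p$ and
$$q-p\le\Delta j+2|(p,q]\cap U|.\tag{3}$$
This holds for the root, and it remains true when $U$ grows.

Suppose we must embed a child of such a vertex, so that $j+1\le d$. Let $q'>q$ be the least index outside $U$ that receives an arc from $x_q$. This index exists. If it did not, adding (3) to (2) for $I=(q,N]$ would give
$$N-p\le\Delta d+2|U|<\Delta d+6sm,$$
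contrary to the choice of $p$.

Map the child to $x_{q'}$. Before this step, (2) applies to $I=(q,q'-1]$. The step adds $q'$ to $U$, so afterwards
$$q'-q\le\Delta+2|(q,q']\cap U|.$$
Adding this to (3) gives the invariant for the child. Hence the embedding can be completed, and it is an out-copy with no label in $\Psi$.

For in-copies, apply the same argument with all arcs reversed. ∎

## 4. Paths

We prove the linear bound for paths in a slightly stronger form, which we need for trees.

**Proposition 9.** *Let $n\ge1000st$, and let $\Phi_1,\Phi_2$ be disjoint sets of colours with $|\Phi_1\cup\Phi_2|\le t$. Every $s$-sparse colouring of $K_n$ contains a rainbow path on $t$ vertices that avoids $\Phi_1$ or avoids $\Phi_2$.*

*Proof.* Put $\Phi=\Phi_1\cup\Phi_2$. It suffices to find such a path with at least $t$ vertices. By Lemma 4, we may assume that we have layers $B,A$ as in Section 2 and a set $W$ below them with $|W|\ge80st$.

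Suppose $B$ has at least $60st$ light vertices. Start with one vertex of $W$. While the current path has fewer than $t$ vertices, use Lemma 7 to connect its last vertex to a new vertex of $W$, forbidding $\Phi$ and all vertices and colours already used. This produces a rainbow path with at least $t$ vertices that avoids $\Phi$.

We may therefore assume that $B$ has fewer than $60st$ light vertices. Let $X$ be the set of heavy vertices whose label is not in $\Phi$. By Lemma 6,
$$|X|\ge(400-60-3)st=337st.$$

By a *directed path* we mean a sequence of vertices of $X$ with distinct labels, with an arc from each vertex to the next. A directed path is rainbow and avoids $\Phi$. So we may assume that every directed path has fewer than $t$ vertices.

**Step 1: choosing hooks.** A *hook* is a path $v_1\dots v_j$ in $X$, with $j\ge2$, such that

- its vertices have distinct labels;
- $v_1\dots v_{j-1}$ is a directed path;
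- the colour $c(v_{j-1}v_j)$, called its *special colour*, is not the label of any of its vertices.

A hook has at most $t$ vertices. It is rainbow, and the labels of its two ends do not appear on its edges.

Choose hooks $H_1,H_2,\dots$ greedily for as long as possible. At each step, take a longest hook whose labels are disjoint from the labels of the earlier hooks, and whose special colour differs from the earlier special colours. Then $|H_1|\ge|H_2|\ge\cdots$. Let $M=\sum_i|H_i|$, and let $\rho_\ell$ be the number of chosen hooks with more than $\ell$ vertices.

**Step 2: $M\ge6t$.** Let $X'$ consist of the vertices of $X$ whose label is not a label of any chosen hook. By Lemma 6, $|X\setminus X'|\le3sM$.

Call $v\in X'$ *$\ell$-robust* if, for every set $\Psi$ of at most two colours with $\lambda(v)\notin\Psi$, some directed path in $X'$ with $\ell$ vertices ends at $v$ and has no label in $\Psi$. Every vertex of $X'$ is $1$-robust, and none is $\ell$-robust for $\ell\ge t$. Hence $X'$ is the union of the sets
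$$X_\ell=\{v\in X': v\text{ is $\ell$-robust but not $2\ell$-robust}\},$$
where $\ell$ runs over the powers of two $1,2,4,\dots$ that are less than $t$.

We claim that the rogue edges inside $X_\ell$ use at most $\rho_\ell$ colours. Let $xy$ be such an edge. Since $x$ is $\ell$-robust, some directed path in $X'$ with $\ell$ vertices ends at $x$ and has no label in $\{c(xy),\lambda(y)\}$. Appending $y$ gives a hook in $X'$ with $\ell+1$ vertices and special colour $c(xy)$.

If $c(xy)$ were not the special colour of one of $H_1,\dots,H_{\rho_\ell}$, this hook would have been eligible at step $\rho_\ell+1$. Then $H_{\rho_\ell+1}$ would exist and have more than $\ell$ vertices, contrary to the definition of $\rho_\ell$. This proves the claim.

Apply the in-copy version of Lemma 8 to $X_\ell$, with $d=2\ell$ and $m=4\ell\ge2\ell+2$. A vertex with the property in that lemma would be $2\ell$-robust, as we see by taking $R$ to be a path on $2\ell$ vertices rooted at an end. No vertex of $X_\ell$ is $2\ell$-robust, so
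$$|X_\ell|\le16s\ell\rho_\ell+48s\ell .$$
Summing over the powers of two less than $t$, we have $\sum_\ell\ell\le2t$ and
$$\sum_\ell\ell\rho_\ell=\sum_i\ \sum_{\ell<|H_i|}\ell\le2M.$$
Therefore
$$337st\le|X|\le3sM+32sM+96st,$$
which gives $M\ge6t$.

**Step 3: removing conflicts.** Draw an arrow from $H_i$ to $H_j$ if the special colour of $H_i$ is a label of $H_j$. There are no loops, and at most one arrow leaves each hook. Every subgraph of the underlying graph thus has average degree at most $2$, so the hooks can be partitioned into three families that span no arrow. Split each family in two, according to whether the special colour lies in $\Phi_1$.

One of the six resulting families has at least $t$ vertices in total. Let $\mathcal H$ be a minimal subfamily of it with at least $t$ vertices in total, and let $p$ be the number of hooks in $\mathcal H$. Each hook has between $2$ and $t$ vertices. Hence $\mathcal H$ has fewer than $2t$ vertices in total, and $2(p-1)<t$.

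The labels and special colours of $\mathcal H$ are all distinct. The labels avoid $\Phi$. The special colours either all avoid $\Phi_1$, or all lie in $\Phi_1$ and hence avoid $\Phi_2$.

**Step 4: joining the hooks.** Arrange the hooks of $\mathcal H$ in any order. Join the last vertex $x$ of each hook to the first vertex $x'$ of the next by a path $x\,w\,u\,w'\,x'$, chosen as follows.

Take a new vertex $u\in W$. Apply Lemma 5 twice to choose new vertices $w\in A(x)$ and $w'\in A(x')$. We require $c(uw)$ and $c(uw')$ to avoid $\Phi$, all labels and special colours of $\mathcal H$, and all colours chosen in earlier applications of Lemma 5. In each application we forbid at most $2(p-1)<t$ vertices of $A$, and at most $t+2t+p+2(p-1)\le5t$ colours.

The edges $xw$ and $w'x'$ have colours $\lambda(x)$ and $\lambda(x')$, which appear nowhere else on the resulting path. So this path is rainbow, has at least $t$ vertices, and avoids $\Phi_1$ or $\Phi_2$. ∎

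## 5. Trees

### 5.1 Cutting the tree

Let $T$ be a rooted tree with $t$ vertices. A *leaf* of a rooted tree is a vertex with no children. Let $h(x)$ be the height of the subtree formed by $x$ and its descendants. Let $T_j$ be the subgraph induced by $\{x:h(x)\ge j\}$. It is either empty or a subtree containing the root.

The leaves of $T_j$ are the vertices with $h(x)=j$. The subtrees of $T$ rooted at these vertices are disjoint, and each has at least $j+1$ vertices. Hence
$$T_j\text{ has at most }t/(j+1)\text{ leaves.}\tag{4}$$

Fix $k=431$. A *linear forest* is a disjoint union of paths.

**Lemma 10.** *Let $d\ge k$ and $b\in\{3,4\}$. There are at most $4t/(d+1)$ disjoint paths in $T_d$, called slots, each with $b$ vertices, such that the following hold.*

*(i) No edge joins two different slots. Every vertex of a slot has exactly two neighbours in $T_k$, and both lie in $T_d$.*

*(ii) The forest $F$ obtained from $T_d$ by deleting the vertices of all slots is the disjoint union of a linear forest and a forest $F_0$ with $|F_0|\le t/24$.*

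*Proof.* We may assume that $T_d$ is nonempty. *Mark* a vertex of $T_d$ if it is the root, is a leaf of $T_d$, or has at least two children in $T_k$. In any rooted tree, the number of vertices with at least two children is less than the number of leaves. So by (4), at most $2t/(k+1)=t/216$ vertices are marked.

An unmarked vertex of $T_d$ has a parent and exactly one child in $T_k$, and both lie in $T_d$. Deleting the marked vertices from $T_d$ therefore leaves descending paths, which we call *runs*. The lowest vertex of each run is the parent of a marked vertex, so there are at most $t/216$ runs. Call a run *long* if it has at least $9$ vertices.

Now delete from $T_d$ only the vertices with at least two children in $T_d$. The components are again descending paths, which we call *chains*. Every run lies in a chain. The lowest vertex of a chain is a leaf of $T_d$ or the parent of a deleted vertex. By (4), there are at most $2t/(d+1)$ chains.

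In each chain containing a long run, take two slots: the top $b$ vertices of its highest long run, and the bottom $b$ vertices of its lowest long run. At least one vertex of the chain lies between these two slots, even if the two runs coincide. There are at most $4t/(d+1)$ slots in all, and (i) holds.

The vertices of a chain strictly between its two slots form a path, which is a component of $F$. These components make up the linear forest. Every other vertex of $F$ is marked or lies in a run with at most $8$ vertices. There are at most $9t/216=t/24$ such vertices. ∎

### 5.2 Proof of Theorem 2

We use induction on $t$, the case $t=1$ being trivial. Let $t\ge2$. By adding vertices and edges, we may assume that the forest is a tree $T$ with exactly $t$ vertices. Root it arbitrarily.

Apply Lemma 4. In case (a) we are done. So we may assume that we have layers
$$Z_0,\ Z_1,\ \dots,\ Z_{k-1},\ B,\ A,$$
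in this order, with $|Z_j|=10st$, $|B|=400st$ and $|A|=60st$. Below them is a set $W$ with
$$|W|\ge32000st-2(4310+400+60)st\ge22000st.$$

We will embed $F$, then $T_d$, then $T_k$, and finally $T$. The embedding will be injective and rainbow throughout. In particular, it never uses more than $t$ vertices or $t$ colours.

**Step 1: choosing the parameters.** We distinguish two cases.

*Light case: $B$ has at least $60st$ light vertices.* Put $d=k$ and $b=3$.

*Heavy case: $B$ has fewer than $60st$ light vertices.* Choose rogue edges $x_1y_1,\dots,x_ry_r$, with $r\le t$ as large as possible, such that the $3r$ colours
$$\lambda(x_i),\quad c(x_iy_i),\quad \lambda(y_i)\qquad(1\le i\le r)$$
are all distinct. We allow $r=0$. Let $\Gamma$ be the set of these colours, and put
$$d=\max\left\{k,\left\lfloor\frac{8t}{r+1}\right\rfloor\right\},\qquad b=4.$$

In either case, apply Lemma 10 to obtain the slots and the forests $F$ and $F_0$. In the heavy case, the number of slots is at most $4t/(d+1)<(r+1)/2$. Being an integer, it is at most $r/2$.

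**Step 2: embedding $F$ in $W$.** Take disjoint sets $W_1,W_2\subseteq W$ of sizes $16000st$ and $6000st$.

Twelve disjoint copies of $F_0$ form a forest with at most $\lfloor t/2\rfloor$ vertices. By induction, $W_1$ contains a rainbow copy of this forest. Let $\Phi_1$ be the set of colours on the first six copies of $F_0$, and $\Phi_2$ the set of colours on the other six.

By Proposition 9, with $6t$ in place of $t$, the set $W_2$ contains a rainbow path on $6t$ vertices avoiding $\Phi_i$ for some $i\in\{1,2\}$. This path contains six disjoint copies of the linear forest in Lemma 10(ii). Combine them with the six copies of $F_0$ corresponding to $\Phi_i$. We obtain six disjoint copies of $F$ in $W$ whose union is rainbow.

In the light case, keep any one of these copies.

In the heavy case, keep a copy that uses at most $|\Gamma|/6=r/2$ colours of $\Gamma$. Then at least $r/2$ of the edges $x_iy_i$ have none of their three associated colours on this copy. Assign a different such edge to each slot.

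**Step 3: filling the slots.** Treat the slots one at a time. By Lemma 10(i), each slot is the interior of a path joining two distinct vertices of $F$. Let $u,u'\in W$ be their images.

In the light case, Lemma 7 gives a rainbow path from $u$ to $u'$ with three new internal vertices and only new colours. Map the slot to its interior.

In the heavy case, let $x_iy_i$ be the edge assigned to the slot. Apply Lemma 5 twice to choose distinct new vertices $w\in A(x_i)$ and $w'\in A(y_i)$ such that $c(uw)$ and $c(u'w')$ are distinct, unused, and outside $\Gamma$. At most $4t$ colours are forbidden each time. Map the slot to the interior of the path
$$u\,w\,x_i\,y_i\,w'\,u'.$$
Its three middle edges have colours $\lambda(x_i)$, $c(x_iy_i)$ and $\lambda(y_i)$. These appear neither on our copy of $F$ nor on the path for any other slot.

We now have a rainbow copy of $T_d$ in $W\cup A\cup B$.

**Step 4: extending to $T_k$.** If $d=k$, there is nothing to do. Otherwise we are in the heavy case and $d=\lfloor8t/(r+1)\rfloor>k$. This implies $r<t$ and $rd\le8t$.

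Let $X$ be the set of heavy vertices whose label is not in $\Gamma$. By Lemma 6,
$$|X|\ge(400-60-9)st=331st.$$
Since $r<t$ and $r$ is as large as possible, every rogue edge inside $X$ has its colour in $\Gamma$. Apply the out-copy version of Lemma 8 to $X$, with $\rho=3r$, height $d$, and $m=3t$. The set $Y$ of vertices with the property in that lemma satisfies
$$|Y|\ge\frac{331st}{2}-12srd-18st\ge(165-96-18)st\ge10st.$$

Each component $R$ of $T_k-V(T_d)$ is a rooted tree of height less than $d$. If $T_d$ is nonempty, the parent of the root of $R$ lies in $T_d$. By Lemma 10(i), this parent is not in a slot, so its image $u$ lies in $W$.

Embed these components one at a time. For a component $R$, use Lemma 5 to choose an unused $v\in Y$ such that $c(uv)$ is unused, and map the root of $R$ to $v$. If $T_d$ is empty, there is at most one component and its root has no parent, so we take any $v\in Y$.

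Let $\Psi_0$ consist of all edge colours used so far, including $c(uv)$ if it is defined, together with the labels of all heavy vertices used so far. Put $\Psi=\Psi_0\setminus\{\lambda(v)\}$. Then $|R|+|\Psi|\le3t$. Since $v\in Y$, there is an out-copy of $R$ in $X$, rooted at $v$, with no label in $\Psi$.

The non-root vertices of this out-copy have distinct labels, all outside $\Psi\cup\{\lambda(v)\}\supseteq\Psi_0$. Hence these vertices are new. Its edge colours are these same labels, so they are distinct and new as well.

After treating all components, we have a rainbow copy of $T_k$ in $W\cup A\cup B$.

**Step 5: extending to $T$.** It remains to embed the vertices $x$ with $h(x)<k$. Treat parents before children, and map $x$ into $Z_{h(x)}$.

If $x$ is the root of $T$, choose its image in $Z_{h(x)}$ arbitrarily. Otherwise, the parent of $x$ has a larger value of $h$. Its image therefore lies in $W\cup A\cup B$ or in some $Z_j$ with $j>h(x)$, and so is below $Z_{h(x)}$. Lemma 5 gives an unused vertex of $Z_{h(x)}$ joined to that image by an edge of an unused colour. Map $x$ to this vertex.

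This completes a rainbow copy of $T$, and proves Theorem 2. ∎

## References

1. P. Erdős and R. Rado, A combinatorial theorem, *J. London Math. Soc.* 25 (1950), 249–255.
2. A. Girão, F. Illingworth, L. Michel, M. Savery and A. Scott, Flashes and rainbows in tournaments, arXiv preprint, 2023.
3. L. Gishboliner, A. Milojević, B. Sudakov and Y. Wigderson, Canonical Ramsey numbers of sparse graphs, arXiv:2410.08644.
4. F. Havet and S. Thomassé, Median orders of tournaments: a tool for the second neighborhood problem and Sumner's conjecture, *J. Graph Theory* 35 (2000), 244–256.
5. R. E. Jamison, T. Jiang and A. C. H. Ling, Constrained Ramsey numbers of graphs, *J. Graph Theory* 42 (2003), 1–16.
6. M. Krivelevich, Embedding spanning trees in random graphs, *SIAM J. Discrete Math.* 24 (2010), 1495–1500.
7. H. Lefmann, V. Rödl and R. Thomas, Monochromatic vs multicolored paths, *Graphs Combin.* 8 (1992), 323–332.
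8. P.-S. Loh and B. Sudakov, Constrained Ramsey numbers (with an appendix by O. Pikhurko and B. Sudakov), *Combin. Probab. Comput.* 18 (2009), 247–258; arXiv:0706.2107.
9. P. Wagner, An upper bound for constrained Ramsey numbers, *Combin. Probab. Comput.* 15 (2006), 619–626.
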